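# Treewidth Is Probably the Right Exponent Exactly When an Induced Minor Is Excluded

Claude

*Autonomous unpublished manuscript*

## Abstract

Colored Subgraph Isomorphism for a pattern graph $H$ can be solved in time $O(n^{\mathrm{tw}(H)+1})$. Marx conjectured that no class of patterns admits an exponent $o(\mathrm{tw}(H))$, and Bringmann and Slusallek left the existence of such classes as an open problem. The algorithms that recently refuted the Exponential Time Hypothesis (ETH) show that such classes exist. They also leave the ETH-based lower bounds for this problem without a foundation.

In this paper, we determine where treewidth can be beaten. Assume that at least one of Max-Cut and Subset Sum requires exponential time. We prove the following dichotomy for every class $\mathcal H$ of patterns that is closed under vertex deletion.

> If $\mathcal H$ excludes some graph as an induced minor, then every $H\in\mathcal H$ requires time $n^{\Omega(\mathrm{tw}(H))}$.
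>
> Otherwise, $\mathcal H$ contains patterns of arbitrarily large treewidth $t$ that can be detected in time $n^{O(t/\sqrt{\log t})}$.

The lower bound holds for each individual pattern and loses no logarithmic factor. It covers minor-free graphs and dense classes such as string graphs. The proof has two parts: **(1)** an induced-minor-free graph of treewidth $t$ contains connected sets of congestion $O(1/t)$ of which almost all pairs touch, and **(2)** an erasure code over the integers compensates for the pairs that do not touch. The dichotomy also holds for uncolored Exact Weight Subgraph Isomorphism with polynomially bounded weights.

## 1 Introduction

In **Colored Subgraph Isomorphism**, a pattern graph $H$ is fixed. The input is a host graph with one class of at most $n$ vertices for each vertex of $H$. The task is to pick one vertex per class so that every edge of $H$ is realized. This is the same problem as binary constraint satisfaction with constraint graph $H$, and color-coding [1] reduces ordinary Subgraph Isomorphism to it.

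Dynamic programming solves the problem in time $O(n^{\mathrm{tw}(H)+1})$. Two lines of work have asked whether this is optimal.

- Marx [2] proved under ETH that no class of patterns of unbounded treewidth admits exponent $o(\mathrm{tw}/\log \mathrm{tw})$. He conjectured that the logarithm can be removed.
- Bringmann and Slusallek [3] constructed, under the Hyperclique hypothesis, patterns whose exponent is exactly $\mathrm{tw}(H)+1$. They asked for a classification of such hard patterns, and whether some class admits exponent $o(\mathrm{tw})$.

Both hypotheses were refuted in 2026 [4, 5, 6]. Moreover, the refutation of ETH extends to large domains. Gaspers' formulation of it [7] immediately gives exponent $O(k/\sqrt{\log k})$ for every cubic pattern on $k$ vertices, although such patterns can have treewidth $\Omega(k)$. So Marx's conjecture is false. For cliques and grids, however, no exponent $o(\mathrm{tw})$ is known. This leads to the following question.

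> *In which classes of patterns can treewidth be beaten, and in which is it the true exponent?*

We answer this question for all *hereditary* classes, that is, all classes closed under vertex deletion. The dividing line is the exclusion of an induced minor.

### 1.1 Related Work

**Lower bounds.** Marx's reduction routes a sparse constraint system through the pattern. Curticapean, Döring, Neuen and Wang [8] simplified this approach and obtained tight bounds under ETH for several families. Routing a sparse system can no longer give a tight bound, because a system with $t$ constraints of bounded arity is itself solvable with exponent $O(t/\sqrt{\log t})$.

Reductions from $k$-Clique are not affected. They give exponent $\Omega(\mathrm{tw})$ for minor-free patterns, via the linear grid theorem of Demaine and Hajiaghayi [9] and Grid Tiling [10]. These reductions embed a clique as a family of *pairwise* touching connected sets; see also [11]. We do not know whether such a family of order $\Omega(\mathrm{tw})$ exists in every induced-minor-free graph, and our reduction does not need one.

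**Induced-minor-free graphs.** Korhonen and Lokshtanov [12] showed that a multicommodity flow whose paths rarely collide yields large induced minors. We use their argument in Section 4.4.

Their separator theorem also relied on a decomposition theorem of Lee [13], in whose proof an error was later found. New proofs of the separator theorem are given in [14, 15], and related low-diameter decompositions appear in [16]. Our Ball Lemma (Lemma 8) is a statement of the same kind for a prescribed set of terminals. We prove it from scratch in the form we need, and we do not regard it as our main contribution.

### 1.2 Hardness Assumptions

In **Quadratic Optimization** we are given an integer $N\times N$ matrix $Q$ and an integer $\theta$. We ask whether some $x\in\{0,1\}^N$ satisfies $x^{\mathsf T}Qx\le\theta$.

**Quadratic hypothesis.** There is a constant $\lambda>0$ such that, for every $\eta>0$, no bounded-error randomized algorithm solves Quadratic Optimization with entries of absolute value at most $2^{\eta N}$ in time $O(2^{\lambda N})$.

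The hypothesis holds if Max-Cut on $N$-vertex graphs requires time $2^{\Omega(N)}$. It also holds if Subset Sum with $N$ numbers requires time $2^{\Omega(N)}$ (Proposition 4). Neither problem is known to reduce to 3-SAT with $O(N)$ clauses, and the known algorithms for both remain exponential; see [17] for Subset Sum.

Some assumption of this type is needed, since our lower bound implies that $k$-Clique requires time $n^{\Omega(k)}$.

### 1.3 Our Results

Let $e(H)$ be the infimum of all $\alpha\ge2$ such that Colored Subgraph Isomorphism for $H$ has a bounded-error randomized algorithm with running time $O(n^\alpha)$. Write $K_h^{(1)}$ for the complete graph $K_h$ with every edge subdivided once.

**A lower bound for each pattern.** Our main technical result is the following.

**Theorem 1.** *Assume the Quadratic hypothesis. There is a constant $c>0$ such that for every $h\ge3$ and every graph $H$ that does not contain $K_h^{(1)}$ as an induced minor,*
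$$e(H)\ \ge\ c\cdot\frac{\mathrm{tw}(H)}{h^4\log h}.$$

The algorithm may be tailored to the single pattern $H$. In particular, the theorem rules out uniform running times $f(H)\,n^{o(\mathrm{tw}(H))}$ on every induced-minor-free class of unbounded treewidth.

**The dichotomy.** For hereditary classes, the condition in Theorem 1 is also necessary.

**Theorem 2.** *Let $\mathcal H$ be a hereditary class of graphs.*

1. *Suppose that some graph is not an induced minor of any member of $\mathcal H$. Then, under the Quadratic hypothesis, $e(H)=\Theta(\mathrm{tw}(H))$ for all $H\in\mathcal H$ with at least one edge. The constants depend only on $\mathcal H$ and $\lambda$.*
2. *Otherwise, unconditionally, $\mathcal H$ contains graphs $H$ of arbitrarily large treewidth with $e(H)=O\big(\mathrm{tw}(H)/\sqrt{\log \mathrm{tw}(H)}\big)$.*

Thus Marx's conjecture holds throughout a hereditary class exactly when the class excludes an induced minor. The first case includes minor-free graphs, string graphs (hence disk and segment graphs), chordal graphs, and graphs without long induced paths. The second includes subcubic graphs, bipartite graphs and line graphs. The algorithm in part 2 is an application of [7]; we only have to find suitable patterns inside the class.

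**Uncolored patterns with weights.** In Exact Weight Subgraph Isomorphism [3], the host is uncolored and has integer node weights. We seek a copy of $H$ of total weight zero.

**Corollary 3.** *For every fixed $g>0$, Theorem 2 also holds for the exponent of Exact Weight Subgraph Isomorphism with weights of absolute value at most $n^g$. The constants may depend on $g$.*

Our results have three limits. They determine exponents only up to constant factors. They do not determine the exponent of each pattern in a class of the second kind. They give no lower bound for patterns that are both uncolored and unweighted.

**Structure of the Paper.** Section 2 outlines the proofs and Section 3 fixes notation. We prove the lower bounds in Section 4 and the upper bound in Section 5. Section 6 treats weights, and Section 7 lists open problems.

## 2 Technical Overview of Our Main Results

### 2.1 Lower Bound

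In an embedding reduction, each variable is stored on a connected set of pattern vertices. Two variables can interact if their sets touch. If each pattern vertex stores only an $O(1/t)$ fraction of an $N$-bit assignment, then the host has size $2^{O(N/t)}$, and exponent $o(t)$ gives a subexponential algorithm.

**Almost all pairs touch.** An induced-minor-free graph of treewidth $t$ has a random path between random terminals that uses each vertex with probability $O(1/t)$. Two independent copies of this path touch with constant probability, since otherwise we could sample a large induced minor. Concatenating a constant number of paths raises the probability to $1-\gamma$, for any constant $\gamma>0$.

**The remaining pairs.** Making *all* pairs touch by further concatenation costs a logarithmic factor. This would erase the distinction between the two cases of Theorem 2. We therefore treat missing contacts as erasures.

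Split $x$ into blocks, so that $x^{\mathsf T}Qx=\sum_a x_a^{\mathsf T}\big(\sum_{a'}Q_{aa'}x_{a'}\big)$. The expression in parentheses is linear in $x$. Hence $x_a$ does not have to meet every other block. It suffices that it meets enough symbols of a linear encoding of $x$.

The encoding must be linear over $\mathbb Z$, have only $O(N)$ bits in total, and be checkable by constraints of bounded arity. A cascade of sparse parity checks, as in the codes of Spielman [18] and of Luby, Mitzenmacher, Shokrollahi and Spielman [19], has all three properties. Its symbols become longer from level to level, but their number halves.

### 2.2 Upper Bound

If a hereditary class contains all graphs as induced minors, it contains a model of a subdivided cubic expander on $k$ vertices. After pruning, this model consists of $k$ pieces of bounded treewidth, glued at single vertices. Each piece can be summarized as a ternary constraint, and the algorithm of [7] applies.

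## 3 Preliminaries

### 3.1 General Notation and Nomenclature

Graphs are finite and simple, and $[K]=\{1,\dots,K\}$. A vertex set is *connected* if it is nonempty and induces a connected subgraph. Two vertex sets *touch* if they intersect or are joined by an edge. We identify a path with its vertex set when convenient.

A graph $F$ is an *induced minor* of $H$ if there are disjoint connected sets $X_u\subseteq V(H)$, for $u\in V(F)$, such that distinct $X_u$ and $X_v$ touch exactly when $uv\in E(F)$. Every graph on at most $h$ vertices is an induced minor of $K_h^{(1)}$. Hence a class that excludes some induced minor also excludes $K_h^{(1)}$ for some $h\ge3$.

### 3.2 Treewidth and Well-Linked Sets

A set $W\subseteq V(H)$ is *well-linked* if, for all disjoint $A,B\subseteq W$ with $|A|=|B|$, there are $|A|$ vertex-disjoint paths from $A$ to $B$. We use two standard facts.

- Every graph $H$ has a well-linked set of size at least $\mathrm{tw}(H)$ [20].
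- There are cubic graphs with arbitrarily many vertices $k$ and treewidth $\Omega(k)$, namely cubic expanders [21].

### 3.3 Consequences of Max-Cut and Subset Sum Hardness

**Proposition 4.** *If the Quadratic hypothesis fails, then for every $\varepsilon>0$ both Max-Cut and Subset Sum (with numbers of $\mathrm{poly}(N)$ bits) have randomized algorithms with running time $O(2^{\varepsilon N})$.*

*Proof.* Choose $\eta>0$ such that instances with entries bounded by $2^{\eta N}$ can be solved in time $O(2^{\varepsilon N/2})$. For Max-Cut, let $Q$ be the negative of the Laplacian matrix.

For Subset Sum, reduce all numbers modulo a random prime of $O(N)$ bits. With high probability this creates no false solution. After enumerating the $O(N)$ possible multiples of the prime, we have one integer equation with $O(N)$-bit coefficients.

Write the coefficients in base $2^{\lfloor\eta N/3\rfloor}$ and enumerate the carries, of which there are $N^{O(1/\eta)}$ combinations. This leaves $O(1/\eta)$ linear equations with coefficients of size $O(N2^{\eta N/3})$. Using $x_i^2=x_i$, the sum of their squared errors equals $x^{\mathsf T}Qx$ plus a constant. For large $N$, the entries of $Q$ are bounded by $2^{\eta N}$. We test whether this sum can be zero. ∎

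## 4 Hardness Results

### 4.1 Touching Families

**Definition 5.** An *$(s,\gamma)$-touching family* in $H$ is a nonempty list $B_1,\dots,B_K$ of connected sets, with repetitions allowed, such that

- every vertex belongs to at most $K/s$ members of the list, and
- every member touches at least $(1-\gamma)K$ members of the list.

Theorem 1 follows by applying the second of the next two lemmas with the constant $\gamma$ of the first.

**Lemma 6 (The Coding Lemma).** *There are absolute constants $\gamma\in(0,1/4]$ and $c_0>0$ with the following property. Assume the Quadratic hypothesis with constant $\lambda$. If $H$ has an $(s,\gamma)$-touching family, then $e(H)\ge c_0\lambda s$.*

**Lemma 7 (The Touching Lemma).** *Fix $\gamma\in(0,1)$. Let $h\ge3$, and let $H$ be a graph with at least one edge and no $K_h^{(1)}$ induced minor. Then $H$ has an $(s,\gamma)$-touching family with $s=\Omega_\gamma\big(\mathrm{tw}(H)/(h^4\log h)\big)$.*

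### 4.2 Proof of the Coding Lemma

We use the existence of bipartite unique-neighbor expanders [22] in the following form. There are constants $d\ge2$ and $\gamma\in(0,1/4]$ such that, for every even $q$, some matrix $P_q\in\{0,1\}^{(q/2)\times q}$ has these two properties:

- every row and every column contains at most $d$ ones;
- for every nonempty set $S$ of at most $\gamma q$ columns, some row contains exactly one $1$ in the columns of $S$.

Random biregular graphs give such matrices for large $q$. For the remaining $q$, the second property is vacuous once $\gamma$ is small enough. Put $D=\lceil\log_2 d\rceil$.

Let $B_1,\dots,B_K$ be an $(s,\gamma)$-touching family in $H$. Choose $J\ge1$ with $2^J\ge(J+1)s$, and put $m=2^JK$. These numbers depend only on $H$ and the family.

Let $(Q,\theta)$ be an instance with entries bounded by $2^{\eta N}$, where $\eta$ is chosen at the end. By adding fewer than $m$ dummy variables, we may assume that $m$ divides $N$.

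**1. Encoding the assignment.** Split $x$ into blocks $x_1,\dots,x_m\in\{0,1\}^{N/m}$. These are the *symbols of level $0$*. For $0\le j\le J$, level $j$ consists of $m_j=m/2^j$ symbols.

The symbols of level $j+1$ are obtained by applying $P_{m_j}$ over the integers to the symbols of level $j$. Thus each symbol $y$ of level $j+1$ satisfies a *defining equation*
$$y=\sum_{z\in\mathrm{In}(y)}z,$$
where $\mathrm{In}(y)$ is a set of at most $d$ symbols of level $j$. Each symbol lies in at most $d$ sets $\mathrm{In}(y)$.

A symbol of level $j$ ranges over $\{0,\dots,d^j\}^{N/m}$, so it has at most $(j+1)DN/m$ bits. Give every symbol $z$ a *type* $\tau(z)\in[K]$, so that each type occurs exactly $m_j/K$ times in level $j$.

**2. Placing the symbols.** Since $\gamma\le1/4$, any two members of the family are both touched by at least $K/2$ members. In particular, $B_1\cup\dots\cup B_K$ is connected.

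For every pair $(z,y)$ with $z\in\mathrm{In}(y)$, choose an index $\iota(z,y)$ such that $B_{\iota(z,y)}$ touches both $B_{\tau(z)}$ and $B_{\tau(y)}$. Within each level, make these choices one at a time, always taking a valid index that has been used least often.

There are at most $dm_j$ pairs with $z$ in level $j$, and each has at least $K/2$ valid indices. Hence each index is chosen at most $2dm_j/K+1\le3dm_j/K$ times in that level.

The *carrier* of a symbol $z$ of level $j<J$ is the connected set
$$B_{\tau(z)}\ \cup\bigcup_{y:\ z\in\mathrm{In}(y)}\big(B_{\iota(z,y)}\cup B_{\tau(y)}\big).$$
The carrier of a symbol of level $J$ is $B_1\cup\dots\cup B_K$.

For $j<J$, a fixed index occurs in the carriers of at most $(1+3d+d/2)\,m_j/K\le5dm_j/K$ symbols of level $j$. A vertex of $H$ therefore lies in the carriers of at most $5dm_j/s$ such symbols. The total number of bits in the symbols whose carriers contain a given vertex is at most
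$$\sum_{j<J}\frac{5dm_j}{s}\cdot\frac{(j+1)DN}{m}\ +\ K\cdot\frac{(J+1)DN}{m}\ \le\ \frac{20dDN}{s}+\frac{DN}{s}\ \le\ \frac{C_0N}{s},\tag{1}$$
where $C_0=21dD$. Here we used $\sum_{j\ge0}(j+1)2^{-j}=4$ and the choice of $J$.

**3. Rewriting the objective.** Fix $i\in[K]$. Call a symbol $z$ *visible from $i$* if it has level $J$ or if $B_{\tau(z)}$ touches $B_i$. In level $j$, at most $\gamma m_j$ symbols are not visible.

We claim that every symbol is an integer linear combination of symbols visible from $i$, with coefficients that do not depend on $N$ or $x$. We argue by downward induction on the level; the claim is trivial for level $J$.

Suppose it holds for level $j+1$. Let $S$ be the set of symbols of level $j$ that have not yet been expressed, initially the invisible ones. While $S$ is nonempty, some defining equation contains exactly one member of $S$. That equation expresses this member through symbols already handled, so we can remove it from $S$. This proves the claim.

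Write $Q_{aa'}$ for the blocks of $Q$. For each $a$, substitute the expressions for $i=\tau(x_a)$ into $\sum_{a'}Q_{aa'}x_{a'}$. This gives integer matrices $M_{a,z}$, with entries of size $O_H(2^{\eta N})$, such that
$$x^{\mathsf T}Qx=\sum_{a=1}^m\ \sum_{z\text{ visible from }\tau(x_a)}x_a^{\mathsf T}M_{a,z}\,z\tag{2}$$
whenever all defining equations hold.

There are at most $2m^2$ terms in (2), and each has absolute value $O_H(N^22^{\eta N})$. Enumerate all tuples $(g_{a,z})$ of integers in this range whose sum is at most $\theta$. There are at most $2^{2m^2\eta N}\mathrm{poly}(N)$ tuples.

The instance is a yes-instance exactly if, for some tuple, the symbols can be assigned values that satisfy all defining equations and all *value equations* $x_a^{\mathsf T}M_{a,z}z=g_{a,z}$.

**4. Constructing the host graph.** Fix a tuple. Place the defining equation of $y$ at any vertex of $B_{\tau(y)}$. This vertex lies in the carrier of $y$ and in the carriers of all members of $\mathrm{In}(y)$.

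The carriers of the two symbols in a value equation touch. Place that equation at a common vertex of the carriers, or on an edge between them.

For $v\in V(H)$, let the class of $v$ consist of all assignments to the symbols whose carriers contain $v$ that satisfy the equations placed at $v$. For $uv\in E(H)$, join two assignments if they agree on their common symbols and satisfy the equations placed on $uv$.

Every solution of the equations gives a colored copy of $H$. Conversely, carriers are connected, so a colored copy assigns a single value to each symbol. These values satisfy all equations.

**5. Running time.** By (1), every class has at most $n=2^{C_0N/s}$ vertices. The host can be built in time $n^2\,\mathrm{poly}(N)$.

Suppose that $e(H)<\lambda s/(2C_0)$. Then each host instance can be built and solved in time $2^{\lambda N/2}\mathrm{poly}(N)$. This includes the repetitions needed to make the total error probability small.

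With $\eta=\lambda/(8m^2)$, the total running time is $2^{3\lambda N/4}\mathrm{poly}(N)$. This contradicts the Quadratic hypothesis, so the lemma holds with $c_0=1/(2C_0)$. ∎

### 4.3 The Ball Lemma

Let $\omega\colon V(H)\to\mathbb R_{\ge0}$ be a weight function. The weight of a path is the total weight of its vertices, including both ends.

For $X\subseteq V(H)$, let $d_X(u,v)$ be the least weight of a $u$–$v$ path in $H[X]$. This function is symmetric and satisfies the triangle inequality. Put $B_X(c,\rho)=\{v\in X:d_X(v,c)\le\rho\}$. We omit the subscript when $X=V(H)$.

**Lemma 8 (The Ball Lemma).** *There is an absolute constant $C$ with the following property. Let $h\ge3$ and $L=C\log h$. Let $H$ have no $K_h^{(1)}$ induced minor, let $W$ be a well-linked set of size $t\ge1$, and let $\omega(V(H))\le t/100$. Then some ball $B(c,L)$ contains more than $0.6t$ vertices of $W$.*

The proof follows the general plan of Klein, Plotkin and Rao [23]. We delete balls one after another and connect them through well-separated terminals. An extremal choice keeps the connecting paths short, which lets us rule out accidental adjacencies by a union bound.

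*Proof.* Suppose that no such ball exists. We construct $K_h^{(1)}$ as an induced minor.

Let $X_0=\{v:\omega(v)\le1\}$. For $X\subseteq X_0$ we use two elementary facts.

- If $v$ lies on a shortest $x$–$c$ path in $H[X]$, then $d_X(x,v)+d_X(v,c)\le d_X(x,c)+1$.
- If $u,v\in X$ are equal or adjacent, then $d_X(u,c)\le d_X(v,c)+1$ for all $c\in X$.

**1. Expanding sets of terminals.** For $U\subseteq W$, let $\partial U$ be the set of vertices of $W\setminus U$ that are joined to $U$ by a path of weight at most $1$.

Among any collection of disjoint paths, at most $t/100$ have weight greater than $1$. Well-linkedness therefore gives
$$|\partial U|\ge\min\{|U|,\,t-|U|\}-t/100 .$$
Define $\Phi(U)=|\partial U|-(t-|U|)/10$. The inequality above gives $\Phi(U)\ge0.11t$ when $0.2t\le|U|\le0.5t$, and $\Phi(U)\ge0.08t$ when $0.5t\le|U|\le0.9t$. Consequently,
$$|U|\ge t/5\ \text{ and }\ \Phi(U)\le t/20\quad\Longrightarrow\quad|U|>0.9t.\tag{3}$$

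Call $U$ *tight* if it satisfies the premises of (3) and no subset of size at least $t/5$ has a smaller value of $\Phi$. Every set satisfying the premises of (3) contains a tight set whose value of $\Phi$ is no larger.

If $U$ is tight, then
$$|\partial A\cap U|\ge|A|/10\qquad\text{for all }A\subseteq U\text{ with }|A|\le0.6t.\tag{4}$$
Indeed, suppose that $Z=\partial A\cap U$ has fewer than $|A|/10$ elements. Then $U'=U\setminus(A\cup Z)$ has more than $0.9t-0.66t\ge t/5$ elements, and $\partial U'\subseteq\partial U\cup Z$. Hence $\Phi(U')\le\Phi(U)+|Z|-|A|/10<\Phi(U)$, a contradiction.

**2. States and their radii.** A *state* is a pair $(X,U)$ such that $X\subseteq X_0$, the set $U\subseteq W\cap X$ is tight, and every path of $H$ of weight at most $1$ that starts in $U$ lies in $X$.

Consider a state. If $B_X(v,\rho)$ contains at most $0.6t$ vertices of $U$, then by (4) the ball $B_X(v,\rho+1)$ contains at least $1.1$ times as many.

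It follows that some ball in $X$ contains more than $0.6t$ vertices of $U$. The least radius $\ell(X,U)$ of such a ball is the *radius* of the state, and the center of such a ball of least radius is a *center* of the state. By our assumption, every state has radius greater than $L$.

For $v\in X$ and $\sigma\ge1$, applying the growth bound $\lfloor\sigma\rfloor-1$ times gives
$$\big|B_X(v,\ell(X,U)-\sigma)\cap U\big|\ \le\ 0.6t\cdot1.1^{2-\sigma}\ \le\ 1.1^{-\sigma}t.\tag{5}$$

Call a state *admissible* if $\Phi(U)\le t/20-t/\ell(X,U)$.

The set $W\cap X_0$ has at least $0.99t$ elements and satisfies $\partial(W\cap X_0)=\emptyset$. So there is a state $(X_0,U_0)$ with $\Phi(U_0)\le0$. It is admissible because $L\ge20$ for large $C$.

Choose an admissible state $(X_1,U_1)$ of maximum radius $\ell$, and put $r=\ell/10$. Since $\ell>C\log h$, a sufficiently large $C$ ensures that
$$r\ge5,\qquad 2h\ell\cdot1.1^{-\ell/2}\le1,\qquad 15h^4(2\ell+1)\cdot1.1^{4-r}<1.\tag{6}$$

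**3. Deleting balls.** We construct states $(X_i,U_i)$ for $i\in[h]$, with radii $\ell_i$ and centers $c_i$, such that
$$\ell\le\ell_i<2\ell\qquad\text{and}\qquad\Phi(U_i)\le t/20-t/\ell+(i-1)\,1.1^{-\ell/2}\,t .$$
Given the $i$-th state with $i<h$, put
$$X_{i+1}=X_i\setminus B_{X_i}(c_i,3r),\qquad D_i=U_i\cap B_{X_i}(c_i,3r+1).$$
By (5), we have $|D_i|\le1.1^{-\ell/2}t$. Removing $D_i$ from $U_i$ increases $\Phi$ by at most $|D_i|$.

By (6), the set $U_i\setminus D_i$ has at least $t/5$ elements and satisfies $\Phi(U_i\setminus D_i)\le t/20-t/(2\ell)$. Let $U_{i+1}$ be a tight subset of it whose value of $\Phi$ is no larger.

A path of weight at most $1$ that starts in $U_{i+1}$ lies in $X_i$. It avoids the deleted ball, because its first vertex is not in $D_i$. Thus $(X_{i+1},U_{i+1})$ is a state.

Both sets have shrunk, so $\ell_{i+1}\ge\ell_i$. If $\ell_{i+1}\ge2\ell$, the new state would be admissible, contradicting the maximality of $\ell$. This completes the construction.

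Write $d_i=d_{X_i}$, and define the *hubs* $A_i=B_{X_i}(c_i,r)$. Each hub is connected. Every vertex of $X_i$ that touches $A_i$ lies in $B_{X_i}(c_i,r+1)$, so
$$A_i\text{ does not touch }X_j\text{ for any }j>i.\tag{7}$$

**4. Connecting the hubs.** Let $T_i=U_i\cap B_{X_i}(c_i,\ell_i)$. Then $|T_i|>0.6t$, so any two of these sets share more than $t/5$ vertices.

For each pair $f=\{i,j\}\subseteq[h]$, choose $x_f$ uniformly from $T_i\cap T_j$, independently of all other pairs. By (5), for $i\in f$, a fixed $v\in X_i$ and $\sigma\ge1$,
$$\Pr[\,d_i(x_f,v)\le\ell_i-\sigma\,]\le5\cdot1.1^{-\sigma}.\tag{8}$$

Fix in advance a shortest path in $H[X_i]$ from each vertex of $T_i$ to $c_i$. For $i\in f$, let the *leg* $P_{f,i}$ be the part of the path from $x_f$ that precedes its first vertex in $A_i$. A leg has weight less than $2\ell$. Each of its vertices $v$ satisfies $d_i(x_f,v)\le\ell_i-r+1$.

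We bound three kinds of bad events.

- **(a) The leg $P_{f,i}$ is empty.** Then $d_i(x_f,c_i)\le r\le\ell_i-r$. By (8), this has probability at most $5\cdot1.1^{-r}$.

- **(b) The leg $P_{f,i}$ touches $A_j$, where $j>i$.** Let $v$ be a vertex of the leg that touches $A_j$. As $A_j\subseteq X_{i+1}$, we have $d_i(v,c_i)>3r-1$, and hence $d_i(x_f,v)\le\ell_i-3r+2$. Also $d_i(v,c_j)\le r+1$. Therefore $d_i(x_f,c_j)\le\ell_i-2r+3\le\ell_i-r$. This has probability at most $5\cdot1.1^{-r}$.

- **(c) The leg $P_{f,i}$ touches $P_{f',j}$, where $f'\ne f$ and $j\ge i$.** Condition on $x_{f'}$. The leg $P_{f',j}$ lies in $X_i$. Split it into at most $2\ell+1$ subpaths of weight at most $2$, and mark one vertex in each. If the legs touch, then some marked vertex $u$ satisfies $d_i(x_f,u)\le\ell_i-r+4$. This has probability at most $5(2\ell+1)\cdot1.1^{4-r}$.

There are at most $3h^4$ bad events. By (6), some choice of the vertices $x_f$ avoids all of them.

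For $f=\{i,j\}$, put $C_f=P_{f,i}\cup P_{f,j}$. By (a), this set is connected and adjacent to both $A_i$ and $A_j$. By (7), (b) and the definition of a leg, it is disjoint from all hubs and touches no hub other than these two. Distinct hubs do not touch by (7), and distinct sets $C_f$ do not touch by (c).

The hubs and the sets $C_f$ therefore exhibit $K_h^{(1)}$ as an induced minor of $H$, a contradiction. ∎

### 4.4 Proof of the Touching Lemma

Let $W$ be a well-linked set of size $t\ge\mathrm{tw}(H)$, and let $L$ be as in Lemma 8.

**1. A flow of small congestion.** Let $\omega$ be a weight function of total weight $t/100$. Let $c$ be the center given by Lemma 8, and put $T=W\cap B(c,L)$.

Since $|W\setminus T|<|T|$, the vertices of $W\setminus T$ can be joined to $T$ by disjoint paths. These paths have total weight at most $t/100$, so
$$\sum_{x\in W}d(x,c)\le tL+t/100 .$$
Thus the average of $d(x,y)$ over $(x,y)\in W^2$ is at most $2L+1$. After rescaling, this average is at most $\kappa/t$ for every weight function of total weight $1$, where $\kappa=100(2L+1)=O(\log h)$.

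Consider the following zero-sum game. One player chooses an $x$–$y$ path for every $(x,y)\in W^2$, and the other chooses a vertex. The first player pays the fraction of the paths that contain this vertex. We have just shown that the value of the game is at most $\kappa/t$.

By the minimax theorem, there are distributions $\mu_{xy}$ on $x$–$y$ paths, with rational probabilities, that have the following property. If $(x,y)$ is uniform in $W^2$ and $P$ is drawn from $\mu_{xy}$, then
$$\Pr[v\in P]\le\kappa/t\qquad\text{for every }v\in V(H).\tag{9}$$
We call $P$ a *random route*.

**2. Random routes touch.** This step is the argument of Korhonen and Lokshtanov [12], with a union bound in place of their use of the local lemma. Let $p$ be the probability that two independent random routes touch. We claim that $p\ge1/(2h^4)$.

Let $F$ be obtained from $K_h$ by replacing each edge with a path of three edges, and orient $F$ arbitrarily. Map the vertices of $F$ to independent uniform elements of $W$. For each edge whose ends are mapped to $x$ and $y$, independently draw a path from $\mu_{xy}$.

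Two edges without a common end receive independent random routes. There are at most $2h^4$ such pairs of edges. If $p<1/(2h^4)$, then in some outcome none of these pairs of routes touch.

In this outcome, let $A_i$ be the union of the routes of the edges at the $i$-th original vertex. The sets $A_i$ are connected and pairwise do not touch.

The route of the middle edge between $i$ and $j$ runs from $A_i$ to $A_j$. It touches no other set $A_l$ and no other middle route. Take a minimal subpath of it from $A_i$ to $A_j$. The interior of this subpath is nonempty, because $A_i$ and $A_j$ do not touch.

These interiors and the sets $A_i$ form a $K_h^{(1)}$ induced minor. This contradiction proves the claim.

**3. Amplification.** Put $q=\lceil2h^4\ln(4/\gamma)\rceil$. Choose independent uniform $x_1,\dots,x_{2q}\in W$, and join consecutive vertices by paths drawn from the corresponding distributions $\mu$. The union $B$ of these paths is connected. By (9), it contains any given vertex with probability at most $2q\kappa/t$.

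The $q$ paths from $x_{2j-1}$ to $x_{2j}$ are independent random routes. Hence two independent copies of $B$ fail to touch with probability at most $(1-p)^q\le\gamma/4$.

Call an outcome of $B$ *good* if an independent copy fails to touch it with probability at most $\gamma/2$. By Markov's inequality, $B$ is good with probability at least $1/2$.

Now condition on $B$ being good. Each vertex is then covered with probability at most $4q\kappa/t$, and each outcome fails to touch an independent sample with probability at most $\gamma$.

All probabilities are rational. Listing the good outcomes with proportional multiplicities gives an $(s,\gamma)$-touching family with
$$s=\frac{t}{4q\kappa}=\Omega_\gamma\!\left(\frac{\mathrm{tw}(H)}{h^4\log h}\right).\qquad∎$$

This completes the proof of Theorem 1. Together with the bound $e(H)\le\mathrm{tw}(H)+1$ for patterns with an edge, it also proves part 1 of Theorem 2.

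## 5 Algorithmic Results

A *Ring CSP* consists of variables with finite domains and of constraints. Each constraint is a function, given as a table, from the assignments of its scope to a commutative ring. The *partition function* is the sum, over all assignments, of the product of the constraint values. The *width* of a constraint is the binary logarithm of the number of assignments to its scope.

We use the following result of Gaspers, which generalizes the algorithms of [4, 5].

**Theorem 9 ([7, Theorem 27]).** *Suppose that all constraints of a Ring CSP have width at most $B$, and that their widths sum to $\Lambda$. Then its partition function can be computed with $2^{O(\Lambda/\sqrt{\log(2+\Lambda/B)})}$ operations, in addition to reading the input. Ring operations count as single steps.*

*Proof (of part 2 of Theorem 2).* Let $F$ be a cubic graph on $k$ vertices with treewidth $\Omega(k)$, and orient its edges arbitrarily. Some $G\in\mathcal H$ contains the graph obtained by subdividing every edge of $F$ once as an induced minor. Denote the corresponding connected sets by $X_u$ for $u\in V(F)$ and $X_f$ for $f\in E(F)$.

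**1. Choosing the pattern.** For an edge $f=(u,v)$, let $R_f$ be a shortest path in $G[X_f]$ that starts at a vertex with a neighbor in $X_u$ and ends at a vertex with a neighbor in $X_v$. This path is induced. Only its first vertex $z_f$ has a neighbor in $X_u$, and only its last vertex has a neighbor in $X_v$.

For each $u$, mark one neighbor in $X_u$ of the relevant end of each of the three incident paths. Let $Y_u$ be an inclusion-minimal connected subset of $X_u$ that contains the marked vertices.

Let $H$ be the subgraph of $G$ induced by all sets $Y_u$ and all paths $R_f$. Then $H\in\mathcal H$. Since $F$ is a minor of $H$, we have $\mathrm{tw}(H)=\Omega(k)$.

**2. Splitting it into pieces.** Let $S_u$ consist of $Y_u$, the vertices $z_f$ of the edges leaving $u$, and the whole paths $R_f$ of the edges entering $u$. Every edge of $H$ lies inside one set $S_u$. The only vertices shared between different sets are the $z_f$, and each $S_u$ contains three of them.

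Take a breadth-first search tree of $H[Y_u]$ rooted at a marked vertex. By minimality, all its leaves are marked, so every layer has at most three vertices. Unions of consecutive layers form a path decomposition of $H[Y_u]$ of width at most $5$.

Add to every bag the three path ends adjacent to $Y_u$. The remaining vertices of $S_u$ form pendant paths. Hence $\mathrm{tw}(H[S_u])\le8$.

**3. Solving an instance.** For each $u$ and each choice of host vertices for the three vertices $z_f\in S_u$, decide whether the choice extends to a colored copy of $H[S_u]$. This takes time $O_H(n^{12})$ in total.

The answers form $k$ ternary constraints with values in $\{0,1\}$, on variables corresponding to the $z_f$. These constraints are simultaneously satisfiable exactly when the host contains a colored copy of $H$.

Pad all domains to size $n$, and apply Theorem 9 with $B=3\log_2n$ and $\Lambda=kB$. We work in $\mathbb Z/2^M\mathbb Z$, where $M=O(k\log n)$ is chosen so that $2^M$ exceeds the number of assignments. This gives $e(H)=O(k/\sqrt{\log k})$.

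Since $\mathrm{tw}(H)=\Omega(k)$, and $k$ can be arbitrarily large, the claim follows. ∎

## 6 The Dichotomy for Uncolored Patterns with Weights

*Proof (of Corollary 3).* For the lower bound, we encode colors in weights, as in [3]. Number the vertices of $H$ by $1,\dots,p$. Take a colored instance and delete all host edges except those between classes that are adjacent in $H$.

Give weight $(p+1)^i$ to every vertex of class $i$, and use the target $\sum_{i=1}^p(p+1)^i$. A set of $p$ vertices has this weight exactly if it contains one vertex from each class. A copy of $H$ on such a set has $|E(H)|$ edges, so it realizes every required adjacency.

To make the target zero, multiply all weights by $p$ and subtract the old target from each. The weights are bounded in terms of $H$, so they are at most $n^g$ for large $n$. Thus Theorem 1 transfers without changing the pattern. The matching upper bound $O(\mathrm{tw}(H)+g)$ on the exponent is proved in [3].

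For the second case, use the patterns from Section 5 and reduce to the colored problem by color-coding. Shift the weights so that they are nonnegative and the target is some $T=O_H(n^g)$. Charge each pattern vertex to one piece $S_u$ that contains it.

Replace the value of the constraint at $u$ by the polynomial $\sum_jX^j$, where $j$ ranges over the weights achievable in that piece. These tables can be computed by dynamic programming in time $O_H(n^{O(1+g)})$.

Apply Theorem 9 over $(\mathbb Z/2^M\mathbb Z)[X]/(X^{T+1})$, with a sufficiently large $M=O(k\log(nT))$. The coefficient of $X^T$ is nonzero exactly if there is a solution. The resulting exponent is $O(k/\sqrt{\log k}+g)$. ∎

## 7 Open Problems

1. Can Theorem 1 be based on the weaker assumption that $k$-Clique requires time $n^{\Omega(k)}$? It would suffice to prove Lemma 7 with $\gamma=0$.
2. What is the correct dependence on $h$ in Theorem 1? We have not tried to optimize the factor $h^4\log h$.
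3. How far can treewidth be beaten in the second case of Theorem 2? In particular, is the exponent $\Theta(k/\sqrt{\log k})$ optimal for cubic expanders on $k$ vertices?
4. Is there a graph parameter that determines $e(H)$ up to a constant factor for every pattern $H$?
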